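# Sharp Furstenberg and projection theorems in all dimensions and codimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $1\le k<n$, $s>0$ and $t$, we determine the least Hausdorff dimension of a subset of $\mathbb R^n$ that meets a $t$-dimensional family of $k$-planes in sets of dimension at least $s$. We also prove the sharp bound for the exceptional set in the Marstrand–Mattila projection theorem, in every dimension and codimension. This confirms a conjecture of Cholak, Csörnyei, Lutz, Lutz, Mayordomo and Stull. Both results follow from one inequality for the mutual information between a random point and a random plane through it. The inequality also gives a sharp $ABC$ sum-product theorem for matrices. The only deep input is the planar theorem of Ren and Wang.

## 1. Introduction

Throughout, $n=k+N$ with $k,N\ge1$. We write $\dim$ for Hausdorff dimension and $z_+=\max\{z,0\}$.

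### 1.1. Previous results

Extending a theorem of Bourgain [Bo], Orponen [Or] proved the following. If $A,B\subset\mathbb R$ are Borel sets of dimensions $\alpha,\beta$, with $0<\beta\le\alpha<1$, then $\dim(A+cB)>\alpha$ for all $c$ outside a set of dimension at most $(\alpha-\beta)/(1-\beta)$. Orponen and Shmerkin [OS1] obtained the sharp threshold $\alpha-\beta$. This *$ABC$ problem* is a model case of two classical questions.

- **Projections.** For $A\subset\mathbb R^n$, how large can the set of $N$-dimensional subspaces $V$ with $\dim\pi_VA<u$ be? Here $\pi_V$ is the orthogonal projection.
- **Furstenberg sets.** Call $E\subset\mathbb R^n$ an *$(s,t)$-Furstenberg set for $k$-planes* if there is a non-empty family $\mathcal L$ of affine $k$-planes with $\dim\mathcal L\ge t$ and $\dim(E\cap L)\ge s$ for all $L\in\mathcal L$. How small can $\dim E$ be?

Building on [OS1], Ren and Wang [RW] answered both questions for $n=2$.

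For projections in higher dimensions, the classical bound is $kN+u-\max\{N,\dim A\}$, due to Kaufman, Mattila and Falconer [Ka, Ma1, Fa1]. He [He] and Gan [Ga1] improved it in certain ranges. Cholak, Csörnyei, N. Lutz, P. Lutz, Mayordomo and Stull [C+] found the sharp bound for $N=1$ and $N=n-1$, and conjectured the answer for all $N$.

For Furstenberg sets, Héra [Hé] proved the general bound
$$\dim E\ge s+\frac{t-(k-\lceil s\rceil)N}{\lceil s\rceil+1}.$$
Zahl [Za] and Gan [Ga2] settled the case of unions of whole lines and whole $k$-planes. The hyperplane case $k=n-1$ was recently settled by Csörnyei and Stull [CS] for $s>n-2$, and by Nie [Ni] for all $s$. The papers [OS2, CSWZ] prove optimal estimates in all codimensions under an additional "spread-out" hypothesis. Over prime fields, Gan [Ga3] identified the exponents for both problems and showed that the planar case implies all the others.

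### 1.2. New results

We answer both questions for all $n$ and $k$. For $0<s\le k$, write
$$s=d+\sigma,\qquad d\in\mathbb Z,\quad 0<\sigma\le1,\qquad t_0=(k-d-1)N.$$
For $0\le t\le t_0$, put $\mathbf F(s,t)=s$. For $t_0<t\le(k+1)N$, write $t=t_0+(d+2)m+\tau$ with $m\in\mathbb Z$ and $0<\tau\le d+2$, and put
$$\mathbf F(s,t)=s+m+\min\Big\{\tau,\frac{\sigma+\tau}2,1\Big\}.$$
This is Gan's index from [Ga3].

**Theorem 1.1.** *Every $(s,t)$-Furstenberg set $E\subset\mathbb R^n$ for $k$-planes satisfies $\dim E\ge\mathbf F(s,t)$. Equality is attained for all $0<s\le k$ and $0\le t\le(k+1)N$.*

For example, for lines in $\mathbb R^3$ with $s=1/2$ and $t=3$, the answer is $9/4$, while Héra's bound is $2$.

**Theorem 1.2.** *Let $A\subset\mathbb R^n$ be analytic, let $a=\dim A$, and let $(a-k)_+<u\le\min\{a,N\}$. Put $d=\lfloor a-u\rfloor$ and $m=\lceil u\rceil-1$. Then*
$$\dim\{V\in G(n,N):\dim\pi_VA<u\}\le kN-(d+1)(N-m)+(2u-a+d-m)_+ .$$

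This proves [C+, Conjecture 1.5]. The bound is best possible for all parameters by [C+, Theorem 1.4].

Both theorems are governed by one threshold. For $s=d+\sigma\in(0,k]$ and $e=m+\gamma\in(0,N]$, with $d,m\in\mathbb Z$ and $\sigma,\gamma\in(0,1]$, define
$$\Theta(s,e)=kN-(d+1)(N-m)+(\gamma-\sigma)_+ .$$
This function is non-negative, non-decreasing in $e$, and left-continuous in $s$.

We write points as $p=(y,w)\in\mathbb R^k\times\mathbb R^N$. We identify the $k$-plane $\{w=My+x\}$ with the $N\times(k+1)$ matrix $L=(M,x)$. A non-empty finite set $X\subset\delta\mathbb Z^\ell$ is a *$(\delta,s,K)$-set* if every ball of radius $r\ge\delta$ contains at most $Kr^s|X|$ of its points. We write $|X|_\delta$ for the $\delta$-covering number.

**Theorem 1.3.** *Let $t>\Theta(s,e)$, $R\ge1$ and $\varepsilon>0$. There is $\eta>0$ such that the following holds for $0<\delta<\eta$. Let $P$ and $\mathcal L$ be sets of points and planes with coordinates in $\delta\mathbb Z\cap[-R,R]$. Let $G\subset P\times\mathcal L$ be a bipartite graph whose edges satisfy $|w-My-x|\le R\delta$. Suppose that the neighbours of each plane form a $(\delta,s,\delta^{-\eta})$-set, and the neighbours of each point form a $(\delta,t,\delta^{-\eta})$-set. Then*
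$$|G|\le\delta^{e-\varepsilon}|P||\mathcal L|.$$

**Theorem 1.4 ($ABC$ for matrices).** *Let $0<\alpha<N$, $0<\beta\le k$ and $t>\lim_{e\downarrow\alpha}\Theta(\beta,e)$. There is $\varepsilon>0$ such that the following holds for $0<\delta<\varepsilon$. Let $A\subset\mathbb R^N$, $B\subset\mathbb R^k$ and $C\subset\mathbb R^{N\times k}$ be non-empty sets with coordinates in $\delta\mathbb Z\cap[0,1]$. Suppose that $|A|\le\delta^{-\alpha}$, that $B$ is a $(\delta,\beta,\delta^{-\varepsilon})$-set, and that $C$ is a $(\delta,t,\delta^{-\varepsilon})$-set. Then some $c\in C$ satisfies*
$$|\{a+cb:(a,b)\in G\}|_\delta\ge\delta^{-\varepsilon}|A|\quad\text{for all }G\subset A\times B\text{ with }|G|\ge\delta^\varepsilon|A||B|.$$
*The threshold for $t$ is sharp.*

For $k=N=1$ this is the theorem of [OS1]. We claim no novelty for the planar cases of these results; see also [DW, WW] for related planar incidence bounds.

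### 1.3. The method

Over a prime field, one can reach the plane by freezing coordinates, as in [Ga3]. In $\mathbb R^n$, freezing coordinates can destroy the non-concentration that the planar theorem requires. Generic projections and slices, used in [C+, CS], repair this for sets of vectors. For sets of matrices, only slices by rows and columns respect incidence, and Marstrand's slicing theorem does not apply to this restricted family.

We avoid the need for such a slicing theorem in three steps.

1. We put the planar theorem in a symmetric form, with no non-concentration hypothesis on the whole set of points or of lines (Section 4).
2. We freeze all of $M$ except an $(N-m)\times(d+1)$ block, using only a trivial count. We then zoom in to a scale at which the block is non-concentrated. The planar theorem gives the fractional part $\gamma$ of $e$ on the remaining scales (Lemma 5.3).
3. We recover the integer part $m$, and the scales lost by zooming, by resampling the point given the frozen rows. The new point and the old plane form another Furstenberg configuration, to which the optimal exponent applies (Lemma 5.2).

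## 2. A calculus of exponents

This section does all the pigeonholing once. The formalism is a Shannon-entropy analogue of the Kolmogorov complexity methods of [LL, CS].

A *model* is a sequence of scales $\delta\to0$ with a finite probability space for each scale. Random objects depend on $\delta$, and $o(1)$ denotes a non-random quantity tending to zero. A *variable* is a random variable taking at most $\delta^{-O(1)}$ values. A *vector* is a variable with values in a fixed bounded subset of a Euclidean space, possibly a space of matrices. For a vector $v$ and $0\le r\le1$, let $[v]_r$ be $v$ with each coordinate rounded down to $\delta^r\mathbb Z$.

An event is *negligible* if its probability is $O(\delta^c)$ for some $c>0$. For real random variables, write $\xi\preceq\zeta$ if $\{\xi>\zeta+\varepsilon\}$ is negligible for every $\varepsilon>0$. Write $\xi\simeq\zeta$ if also $\zeta\preceq\xi$. Define
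$$\imath(X)(\omega)=\log_\delta\mathbb P(X=X(\omega)),\qquad \imath(X\mid Z)=\imath(X,Z)-\imath(Z).$$
Summing over the values of small conditional probability gives:

**(2.1)** If $X$ takes at most $\delta^{-c-o(1)}$ values for each value of $Z$, then $0\le\imath(X\mid Z)\preceq c$.

Call $X$ *regular* if $\imath(X)\simeq h(X)$ for a constant $h(X)$, its *exponent*. If $X$ takes at most $\delta^{-C}$ values, then $\mathbb P(\imath(X)>C+u)\le\delta^u$ for $u>0$. So $\imath(X)$ is uniformly integrable, and a regular variable satisfies
$$h(X)=\lim_{\delta\to0}\frac{H(X)}{\log(1/\delta)},$$
where $H$ is Shannon entropy.

To *refine* a model is to pass to a subsequence and condition on events of probability at least $\delta^{o(1)}$.

**Lemma 2.1.**

*(a) Under refinement, negligible events stay negligible, and the new function $\imath'(X)$ satisfies $\imath'(X)\simeq\imath(X)$. In particular, regular variables stay regular, with the same exponents.*

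*(b) Any countable family of variables can be made regular by a refinement. Any bounded real random variable can be made equal to a constant plus $o(1)$ by a refinement.*

*Proof.* (a) The new measure satisfies $\mathbb P'\le\delta^{-o(1)}\mathbb P$. This gives the first claim and $\imath'(X)\ge\imath(X)-o(1)$. Conversely, the values $z$ with $\mathbb P'(X=z)<\delta^\varepsilon\mathbb P(X=z)$ have total $\mathbb P'$-probability at most $\delta^\varepsilon$.

(b) Let the variables be $X_1,X_2,\dots$. There are constants $C_j$ with $\mathbb P(\imath(X_j)>C_j)\le\delta$. Let $J=J(\delta)\to\infty$ sufficiently slowly. By pigeonholing, there is an event of probability at least $1/\log(1/\delta)$ on which each $\imath(X_j)$, $j\le J$, lies in one subinterval of $[0,C_j]$ of length $1/J$. Condition on this event. Pass to a diagonal subsequence along which each of these intervals converges to a point, and apply (a). The same pigeonholing proves the second assertion. ∎

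**Convention.** Whenever variables are introduced, we refine so that all finite tuples formed from the variables under discussion, and from the roundings of the vectors among them, are regular.

It suffices to arrange this for roundings at rational $r$. Indeed, for $v\in\mathbb R^\ell$, each of $[v]_r$ and $[v]_{r'}$ leaves $O(\delta^{-\ell|r-r'|})$ possibilities for the other, so (2.1) gives regularity for all $r$. Exponents never change once defined. Hence an auxiliary refinement may be discarded after it has been used to prove an inequality between exponents.

Put
$$h(X\mid Z)=h(X,Z)-h(Z),\qquad I(X;Y\mid Z)=h(X\mid Z)-h(X\mid Y,Z),$$
omitting $Z$ when it is constant. These are limits of normalised Shannon quantities. They are therefore non-negative and satisfy the chain rules, and $I$ is symmetric in $X$ and $Y$.

We say that $Z$ *determines* $X$ if $h(X\mid Z)=0$. By (2.1), this holds if $Z$ leaves only $\delta^{-o(1)}$ possibilities for $X$. In entropy inequalities, $X$ may then be treated as a function of $Z$. For $v\in\mathbb R^\ell$, the function $r\mapsto h([v]_r\mid Z)$ is non-decreasing, is $\ell$-Lipschitz, and vanishes at $0$.

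We enlarge models in two ways.

- **Independent variables.** If $U$ is drawn independently, then $I(U;X)=0$ for every old variable $X$.
- **Copies over $Y$.** Given the sample point $\omega$, draw $\omega^*$ from $\mathbb P(\,\cdot\mid Y=Y(\omega))$, and put $X^*=X(\omega^*)$. Then $Y^*=Y$, and tuples of copies have the same exponents as the originals. Moreover, $I(X^*;W\mid Y)=0$ for all old variables $X,W$.

In both cases the vanishing of $I$ comes from an exact linear identity between the functions $\imath$. It therefore survives refinement, by Lemma 2.1(a).

**Lemma 2.2.** *Suppose that $Z$ and $(X_j,Z)$, $j\ge1$, are regular. There are values $z=z(\delta)$ such that, under $\mathbb P(\,\cdot\mid Z=z)$, each $X_j$ is regular with exponent $h(X_j\mid Z)$.*

*Proof.* Enumerate the negligible events $\{|\imath(X_j\mid Z)-h(X_j\mid Z)|>1/l\}$, $j,l\ge1$, as $E_1,E_2,\dots$. By Markov's inequality, $\mathbb P(E_i\mid Z)\le\mathbb P(E_i)^{1/2}$ outside an event of probability at most $\mathbb P(E_i)^{1/2}$. Choose $z$ satisfying these inequalities for all $i\le J(\delta)$, where $J(\delta)\to\infty$ sufficiently slowly. ∎

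A vector $v$ is *$s$-Frostman over $Z$ to depth $b$* if
$$h([v]_r\mid Z)\ge sr\qquad(0\le r\le b).$$
We omit $Z$ if it is constant, and $b$ if $b=1$. The property is preserved when $Z$ is replaced by a variable that $Z$ determines. Lemma 2.1(a) also gives:

**(2.2)** Suppose that, given any value of $Z$, the vector $v$ lies in each ball of radius $\delta^r$ with probability at most $\delta^{sr-o(1)}$, for $0\le r\le1$. Then $v$ is $s$-Frostman over $Z$ after any refinement that makes the variables regular.

## 3. Random projections

Let $0\le j\le\ell$, and split $v\in\mathbb R^\ell$ as $(v',v'')\in\mathbb R^j\times\mathbb R^{\ell-j}$. A *random projection* $\Pi:\mathbb R^\ell\to\mathbb R^j$ is a map
$$\Pi v=v'+Uv'',$$
where the entries of $U$ are drawn independently and uniformly from $\delta\mathbb Z\cap[0,1]$. Thus $h(\Pi)=j(\ell-j)$. The map $\Pi$ also acts on matrices with $\ell$ rows, column by column. In this section $v$ may be such a matrix.

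**Lemma 3.1.** *Let $v$ be a function of a variable $W$, and let $0\le\rho\le r\le1$. If $\max\{|v|,\delta^r\}=\delta^{\rho+o(1)}$ and $|\Pi v|\le\delta^{r-o(1)}$, then $I(\Pi;W)\ge j(r-\rho)$.*

*Proof.* We may assume $j\ge1$ and $\rho<r$. Fix the value of $W$, and replace $v$ by its largest column. Since $|\Pi v|=o(|v|)$, some coordinate of $v''$ has modulus $\gtrsim|v|=\delta^{\rho+o(1)}$. Consider the corresponding column of $U$. Once the other columns are fixed, each of its $j$ entries is confined to an interval of length $\delta^{r-\rho-o(1)}$. By (2.1), $h(\Pi\mid W)\le j(\ell-j)-j(r-\rho)$. ∎

The next lemma is the form that the Marstrand–Mattila projection and slicing theorems take here; compare [CS].

**Lemma 3.2.** *Let $v$ be $s$-Frostman over $Z$, and suppose $I(\Pi;v,Z)=0$.*

*(a) $\Pi v$ is $\min\{s,j\}$-Frostman over $(Z,\Pi)$.*

*(b) If $v$ has one column and $s\ge j$, then $v$ is $(s-j)$-Frostman over $(Z,\Pi,[\Pi v]_1)$.*

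*Proof.* Fix $0\le q\le r\le1$. Let $v^*$ be a copy of $v$ over $Y=(Z,\Pi,[v]_q,[\Pi v]_r)$. Then $|v-v^*|\lesssim\delta^q$ and $|\Pi(v-v^*)|\lesssim\delta^r$. Refine so that $\max\{|v-v^*|,\delta^r\}=\delta^{\rho+o(1)}$ for a constant $\rho\in[q,r]$. We have
$$\begin{aligned}
h([v]_q,[\Pi v]_r\mid Z,\Pi)&=I(v;Y\mid Z)=I(v^*;Y\mid Z)=I(v^*;v,\Pi\mid Z)\\
&=I(v^*;v\mid Z)+I(\Pi;v^*,v,Z).
\end{aligned}$$
The first and last equalities use $I(\Pi;v,Z)=0$. The third uses $I(v^*;v\mid Y)=0$.

Both $v$ and $v^*$ determine $[v]_\rho$, so $I(v^*;v\mid Z)\ge s\rho$. Applying Lemma 3.1 to $v-v^*$ gives
$$h([v]_q,[\Pi v]_r\mid Z,\Pi)\ge s\rho+j(r-\rho).$$
For (a), take $q=0$. For (b), take $r=1$. The right side is then at least $j+(s-j)q$, and we subtract $h([\Pi v]_1\mid Z,\Pi)\le j$. ∎

## 4. The main inequality and its planar case

An *incident pair of type $(k,N)$ and depth $b\in[0,1]$* consists of vectors $p=(y,w)\in\mathbb R^k\times\mathbb R^N$ and $L=(M,x)\in\mathbb R^{N\times(k+1)}$ such that
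$$|w-My-x|\le\delta^{b-o(1)}.$$
The depth is $1$ unless stated otherwise.

**Theorem 4.1.** *Let $(p,L)$ be an incident pair of type $(k,N)$, and let $0<s\le k$ and $0<e\le N$. Each of the following hypotheses implies $I(p;L)\ge e$.*

- **(F)** *$y$ is $s$-Frostman over $L$, and $L$ is $t$-Frostman, where $t\ge e+\Theta(s,e)$.*
- **(S)** *$y$ is $s$-Frostman over $L$, and $M$ is $t$-Frostman over $p$, where $t>\Theta(s,e)$.*
- **(D)** *$p$ is $(s+e)$-Frostman, and $M$ is $t$-Frostman over $p$, where $t>\Theta(s,e)$.*

These are the Furstenberg, symmetric and dual forms of the inequality.

Any statement of this kind implies its **relative form**. In that form, the pair has depth $b$, the Frostman hypotheses hold to depth $b$ with a variable $Z$ added to the conditioning, and the conclusion is
$$I(p;L\mid Z)\ge eb.$$
For $b=0$ this is trivial. For $b>0$, condition on a value of $Z$ by Lemma 2.2, and replace $\delta$ by $\delta^b$. The change of scale divides all exponents by $b$, and the new rounding at $r$ is the old rounding at $br$.

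**Lemma 4.2.** *Fix $(k,N)$. If Theorem 4.1(F) holds for all $s,e,t$, then so do parts (S) and (D).*

*Proof.* Assume the hypotheses (S), and put
$$e_0=\inf_{0<r\le1}\frac{I(p;[L]_r)}r.$$
Since $I(p;L)\ge e_0$, it suffices to show $e_0\ge e$. Suppose $e_0<e$. We have
$$h([L]_r)=I(p;[L]_r)+h([L]_r\mid p)\ge(e_0+t)r,$$
so $L$ is $(e_0+t)$-Frostman. Choose $e_1\in(e_0,e]$ with
$$e_0+t\ge e_1+\Theta(s,e)\ge e_1+\Theta(s,e_1).$$
For each $r$, the pair $(p,[L]_r)$ is incident of depth $r$, and $y$ is $s$-Frostman over $[L]_r$. The relative form of (F) gives $I(p;[L]_r)\ge e_1r$. This contradicts the definition of $e_0$, and proves (S).

Now assume the hypotheses (D). Let $q\in[0,1]$ minimise $r\mapsto h([p]_r\mid L)-sr$, and put $Z=[p]_q$. The minimum is at most $0$, so
$$I(Z;L)=h([p]_q)-h([p]_q\mid L)\ge eq.$$
If $q=1$, we are done. Otherwise put
$$\tilde p=(\tilde y,\tilde w)=\delta^{-q}(p-[p]_q),\qquad \tilde L=\big(M,\ \delta^{-q}(M[y]_q+x-[w]_q)\big).$$
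These are bounded, and form an incident pair of depth $1-q$. Given $(L,Z)$, the variable $[\tilde y]_r$ determines $[p]_{q+r}$ for $r\le1-q$. By the choice of $q$,
$$h([\tilde y]_r\mid\tilde L,Z)\ge h([p]_{q+r}\mid L)-h([p]_q\mid L)\ge sr.$$
Also, $M$ is $t$-Frostman over $(\tilde p,Z)$, which is a function of $p$. The relative form of (S) gives
$$I(p;L\mid Z)\ge I(\tilde p;\tilde L\mid Z)\ge e(1-q).$$
Hence $I(p;L)=I(Z;L)+I(p;L\mid Z)\ge e$. ∎

We now state the planar input. A *dyadic $\delta$-tube* is the union of the lines with slope and intercept in a given dyadic $\delta$-square meeting $[-1,1]\times\mathbb R$. We identify a tube with this square, and a square with its lower left corner.

**Theorem (Ren–Wang [RW, Theorem 4.1]).** *Let $0<s\le1$, $0<t\le2$ and $\varepsilon>0$. There is $\eta_0>0$ such that the following holds for all small dyadic $\delta$. Let $\mathcal Q$ be a $(\delta,t,\delta^{-\eta_0})$-set of dyadic $\delta$-squares in $[0,1)^2$. For each $Q\in\mathcal Q$, let $\mathcal T(Q)$ be a $(\delta,s,\delta^{-\eta_0})$-set of dyadic $\delta$-tubes meeting $Q$, with $K\le|\mathcal T(Q)|\le2K$. Then*
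$$\Big|\bigcup_{Q\in\mathcal Q}\mathcal T(Q)\Big|\ge K\delta^{\varepsilon-\min\{t,(s+t)/2,1\}}.$$

**Lemma 4.3.** *Theorem 4.1 holds for $k=N=1$.*

*Proof.* By Lemma 4.2, it suffices to prove (F). Here $\Theta(s,e)=(e-s)_+$, so we must show
$$I(p;L)\ge\min\{t,(s+t)/2,1\}.$$
We may take $\delta$ dyadic, since changing $\delta$ by a bounded factor changes no exponent.

Put $\bar w=My+x$. The point $(M,x)$ lies on the line of slope $-y$ and intercept $\bar w$. After a fixed translation and rescaling of the two axes, the point lies in $[0,1)^2$ and the slope lies in $[-1,1]$. Let $Q$ be the dyadic $\delta$-square containing the point, and let $T$ be the tube given by the parameters of the line. Then $T$ meets $Q$, $L$ determines $Q$, and $p$ determines $T$. Hence $I(p;L)\ge I(T;Q)$. Moreover, $Q$ is $t$-Frostman, and $T$ is $s$-Frostman over $Q$.

Fix $\varepsilon>0$, and take $\eta<\eta_0/6$ with $1/\eta\in\mathbb N$. Let $G$ be the set of values of $(Q,T)$ at which
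$$\imath(T),\qquad\imath([Q]_r),\qquad\imath([T]_r\mid Q)\qquad(r=0,\eta,2\eta,\dots,1)$$
are all within $\eta$ of the corresponding exponents. Then $\mathbb P(G)\to1$. Put
$$\mathcal Q=\{Q:\mathbb P(G\mid Q)\ge\tfrac12\},\qquad\mathcal T(Q)=\{T:(Q,T)\in G\}.$$

For small $\delta$, the set $\mathcal Q$ has probability at least $1/2$. The probabilities of its elements agree up to a factor $\delta^{-2\eta}$. For the listed $r$, each $\delta^r$-grid cell containing an element of $\mathcal Q$ has probability at most $\delta^{tr-\eta}$. Passing to intermediate radii costs a factor at most $\delta^{-2\eta}$. So $\mathcal Q$ is a $(\delta,t,O(\delta^{-5\eta}))$-set.

The same argument with conditional probabilities shows that $\mathcal T(Q)$ is a $(\delta,s,O(\delta^{-5\eta}))$-set for each $Q\in\mathcal Q$. Also,
$$|\mathcal T(Q)|\ge\tfrac12\delta^{\eta-h(T\mid Q)},\qquad\Big|\bigcup_Q\mathcal T(Q)\Big|\le\delta^{-h(T)-\eta}.$$
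Pass to a subset of $\mathcal Q$ of proportion $\gtrsim1/\log(1/\delta)$ on which $|\mathcal T(Q)|$ is constant up to a factor $2$. The Ren–Wang theorem gives
$$I(T;Q)=h(T)-h(T\mid Q)\ge\min\{t,(s+t)/2,1\}-\varepsilon-2\eta.$$
Let $\eta\to0$ and then $\varepsilon\to0$. ∎

## 5. Proof of the main inequality

### 5.1. One block

**Lemma 5.1.** *Let $(p,L)$ be an incident pair of type $(d+1,N')$, and let $0<\sigma,\varphi\le1$. Suppose that $y$ is $(d+\sigma)$-Frostman over $L$, and that $M$ is $\varphi$-Frostman over $p$. Then $I(p;L)\ge\min\{1,\sigma+\varphi\}$.*

*Proof.* For type $(1,1)$, this follows from the planar case of (S), because $\varphi>(e-\sigma)_+$ whenever $e<\sigma+\varphi$.

In general, draw independent random projections $\Lambda:\mathbb R^{N'}\to\mathbb R$ and $\Pi:\mathbb R^{d+1}\to\mathbb R^d$. Write $\Pi y=y'+Uy''$ and $\theta=(-U,1)\in\mathbb R^{d+1}$, so that
$$y=(\Pi y,0)+y''\theta.$$
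Put $z=[\Pi y]_1$ and $Z=(\Lambda,\Pi,z)$. Then
$$\bar p=(y'',\Lambda w),\qquad\bar L=\big(\Lambda M\theta,\ \Lambda x+\Lambda M(z,0)\big)$$
is an incident pair of type $(1,1)$. Given $Z$, the point $\bar p$ is a function of $p$, and the line $\bar L$ is a function of $L$.

By Lemma 3.2(b), $y$ is $\sigma$-Frostman over $(L,Z)$. Given $Z$, the variable $[y'']_r$ determines $[y]_r$. Hence $y''$ is $\sigma$-Frostman over $(\bar L,Z)$.

By Lemma 3.2(a), the row $\Lambda M$ is $\varphi$-Frostman over $(p,\Lambda)$. Up to a signed permutation of coordinates, multiplying a row by $\theta$ is a random projection to $\mathbb R$, with matrix $U^{\mathsf T}$. A second application of Lemma 3.2(a) shows that $\Lambda M\theta$ is $\varphi$-Frostman over $(p,\Lambda,\Pi)$, and hence over $(\bar p,Z)$.

The relative form of the planar case now gives
$$\min\{1,\sigma+\varphi\}\le I(\bar p;\bar L\mid Z)\le I(p;L\mid Z)\le I(p;L\mid\Lambda,\Pi)=I(p;L).$$
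The last inequality follows from the chain rule, since $z$ is a function of $(p,\Pi)$. ∎

### 5.2. Resampling

Fix $k$, $N$, $s=d+\sigma$, $e=m+\gamma$ and $t\ge e+\Theta(s,e)$, with $\sigma,\gamma\in(0,1]$. Call an incident pair of type $(k,N)$ *admissible* if $y$ is $s$-Frostman over $L$ and $L$ is $t$-Frostman. We may assume that admissible pairs exist. Define
$$e_*=\inf I(p;L),$$
where the infimum is over all admissible pairs in all models. Part (F) asserts that $e_*\ge e$.

In the next two lemmas, $(p,L)$ is admissible, $\Pi:\mathbb R^N\to\mathbb R^m$ is an independent random projection, and
$$Y_q=(\Pi,[L]_q,[\Pi L]_1).$$

**Lemma 5.2.** *For each $q\in[0,1]$ there is $\rho\in[q,1]$ such that*
$$I(p;Y_q)\ge e_*\rho+m(1-\rho).$$

*Proof.* Let $(p^*,L^*)$ be a copy of $(p,L)$ over $Y=Y_q$. The displacement of the new point from the old plane is
$$v=w^*-My^*-x=(M^*-M)y^*+(x^*-x)+O(\delta^{1-o(1)}).$$
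Since $Y^*=Y$, we have $|v|\le\delta^{q-o(1)}$ and $|\Pi v|\le\delta^{1-o(1)}$. Refine so that $\max\{|v|,\delta\}=\delta^{\rho+o(1)}$ for a constant $\rho\in[q,1]$.

Then $(p^*,L)$ is an incident pair of depth $\rho$. The plane $L$ is still $t$-Frostman. For $0\le r\le1$,
$$\begin{aligned}
h([y^*]_r\mid L)&\ge h([y^*]_r\mid L,Y)=h([y^*]_r\mid Y)\\
&=h([y]_r\mid Y)\ge h([y]_r\mid L,\Pi)\ge sr.
\end{aligned}$$
So if $\rho>0$, the pair $(p^*,L)$ is admissible at the scale $\delta^\rho$. By the definition of $e_*$,
$$I(p^*;L)\ge e_*\rho.$$
This also holds trivially if $\rho=0$.

Now $Y$ is a function of $(L,\Pi)$, and $I(p^*;L\mid Y)=I(\Pi;L)=0$. Hence
$$I(p;Y)=I(p^*;Y)=I(p^*;L,\Pi)=I(p^*;L)+I(\Pi;p^*,L).$$
Since $v$ is a function of $(p^*,L)$, Lemma 3.1 shows that the last term is at least $m(1-\rho)$. ∎

### 5.3. A gain on the remaining scales

**Lemma 5.3.** *Let $0<\varepsilon\le\sigma$, and suppose $I(p;L)\le e-2\varepsilon$. Then there is $q\in[0,1-\varepsilon/(kN)]$ such that*
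$$I(p;L)\ge I(p;Y_q)+\gamma(1-q).$$

*Proof.* **Step 1: freeze all but one block.** Draw a further independent random projection $\Sigma:\mathbb R^k\to\mathbb R^{d+1}$, and write $\Sigma y=y'+Vy''$. Write the last $N-m$ rows of $M$ as $(B\ \ C)$, where $B$ has $d+1$ columns. Let $w''$ and $x''$ be the last $N-m$ coordinates of $w$ and $x$. With $D=C-BV$, the incidence relation gives
$$w''=B\,\Sigma y+Dy''+x''+O(\delta^{1-o(1)}).\tag{5.1}$$
Put
$$Z=(\Pi,\Sigma,[\Pi L]_1,[D]_1).$$

Given $(p,\Pi,\Sigma)$, the incidence relation recovers $\Pi x$ from $\Pi M$, up to an error $\delta^{1-o(1)}$. Counting the entries of $\Pi M$ and $D$ therefore gives
$$h(Z\mid p,\Pi,\Sigma)\le mk+(N-m)(k-d-1)=\Theta(s,e)-(\gamma-\sigma)_+ .\tag{5.2}$$
Moreover,
$$(p,Z,[B]_r)\ \text{ determines }\ [L]_r\qquad(0\le r\le1).\tag{5.3}$$
Indeed, $B$ and $D$ give $C$. Then $\Pi M$ gives the first $m$ rows of $M$, and $p$ gives $x$. Each step is Lipschitz, up to an error $\delta^{1-o(1)}$.

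Put $f(r)=h([B]_r\mid p,Z)$. By independence and the hypotheses,
$$h([L]_1\mid p,\Pi,\Sigma)=h([L]_1\mid p)\ge t-I(p;L)\ge\Theta(s,e)+2\varepsilon.$$
Together with (5.2) and (5.3), this yields
$$f(1)\ge(\gamma-\sigma)_++2\varepsilon.$$

**Step 2: choose a scale.** Put $\varphi=(\gamma-\sigma)_++\varepsilon$. Since $\varepsilon\le\sigma$, we have $0<\varphi\le1$. Let $q\in[0,1]$ minimise $f(r)-\varphi r$. Then
$$f(q+r)-f(q)\ge\varphi r\qquad(0\le r\le1-q).\tag{5.4}$$
The minimum is at most $0$, and $f$ is $kN$-Lipschitz. Hence
$$\varepsilon\le(f(1)-\varphi)-(f(q)-\varphi q)\le kN(1-q),$$
which is the required bound on $q$.

**Step 3: rescale.** Put $Z'=(Z,[L]_q)$. Define $\tilde p=(\tilde y,\tilde w)$ and $\tilde L=(\tilde M,\tilde x)$ by
$$\tilde y=\Sigma y,\qquad\tilde w=\delta^{-q}\big(w''-[B]_q\Sigma y-[D]_1y''-[x'']_q\big),$$
$$\tilde M=\delta^{-q}(B-[B]_q),\qquad\tilde x=\delta^{-q}(x''-[x'']_q).$$
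By (5.1), $|\tilde w-\tilde M\tilde y-\tilde x|\le\delta^{1-q-o(1)}$. In particular $\tilde w$ is bounded, since $q<1$. So $(\tilde p,\tilde L)$ is an incident pair of type $(d+1,N-m)$ and depth $1-q$. Note that $\tilde p$ is a function of $(p,Z')$, and $\tilde L$ is a function of $L$.

Since $s\le d+1$, Lemma 3.2(a) shows that $\tilde y$ is $s$-Frostman over $(L,\Pi,\Sigma)$. It is therefore $s$-Frostman over $(\tilde L,Z')$. By (5.3) and (5.4), for $0\le r\le1-q$,
$$h([\tilde M]_r\mid\tilde p,Z')\ge h([\tilde M]_r\mid p,Z')=h([B]_{q+r}\mid p,Z,[B]_q)=f(q+r)-f(q)\ge\varphi r.$$
The relative form of Lemma 5.1 gives
$$I(p;L\mid Z')\ge I(\tilde p;\tilde L\mid Z')\ge\min\{1,\sigma+\varphi\}(1-q)\ge\gamma(1-q).$$

Finally, $Z'$ is a function of $(L,\Pi,\Sigma)$, and it contains $\Sigma$ and $Y_q$. Therefore
$$I(p;L)=I(p;L,\Pi,\Sigma)=I(p;Z')+I(p;L\mid Z')\ge I(p;Y_q)+\gamma(1-q).\qquad∎$$

### 5.4. Proof of Theorem 4.1

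Suppose that $e_*<e$, and put $\varepsilon=\min\{\sigma,\gamma,(e-e_*)/3\}$. Choose an admissible pair with
$$I(p;L)<e_*+\frac{\varepsilon^2}{kN}.$$
Then $I(p;L)\le e-2\varepsilon$. Take $q$ from Lemma 5.3, and then $\rho\in[q,1]$ from Lemma 5.2. Since $e=m+\gamma$,
$$\begin{aligned}
I(p;L)&\ge e_*\rho+m(1-\rho)+\gamma(1-q)\\
&=e_*+(e-e_*)(1-\rho)+\gamma(\rho-q)\\
&\ge e_*+\varepsilon(1-q)\ \ge\ e_*+\frac{\varepsilon^2}{kN}.
\end{aligned}$$
This contradiction proves (F). Lemma 4.2 gives (S) and (D). ∎

## 6. Proofs of Theorems 1.1–1.4

We use the finite stage of the proof of Frostman's lemma [Ma2, Theorem 8.8], which needs no measurability. Here $\mathcal H^t_\infty$ denotes Hausdorff content.

**(6.1)** Let $X\subset\mathbb R^\ell$ be bounded, with $\mathcal H^t_\infty(X)\ge\kappa>0$, and let $\delta$ be dyadic. There is a probability measure on $X$, supported on at most one point of each dyadic $\delta$-cube, that gives mass $O(\kappa^{-1}r^t)$ to every ball of radius $r\ge\delta$.

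To see this, put mass $\delta^t$ on one point of $X$ in each $\delta$-cube meeting $X$. Move up the dyadic tree, scaling down the mass in a cube whenever it exceeds the $t$-th power of the side length. At the end, the maximal cubes in which equality holds cover $X$. So the total mass is $\gtrsim\kappa$, and we normalise.

### 6.1. The lower bound in Theorem 1.1

The case $t\le t_0$ is trivial. Otherwise put $e=\mathbf F(s,t)-s=m+\gamma$, where $\gamma=\min\{\tau,(\sigma+\tau)/2,1\}$. Then
$$e+\Theta(s,e)=t_0+(d+2)m+\max\{\gamma,2\gamma-\sigma\}\le t.$$
Suppose $\dim E<s+e$. By the monotonicity and left-continuity of $\Theta$, we can choose positive numbers $e'<e$, $s'<s$, $t'<t$ and $u$ such that
$$\dim E<u<s'+e',\qquad t'\ge e'+\Theta(s',e').$$

By countable stability of dimension, we may permute coordinates and shrink $\mathcal L$ so that the following hold for some $R$. All planes in $\mathcal L$ are graphs with $|L|\le R$. Also $\mathcal H^{t'}_\infty(\mathcal L)>0$, and
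$$\mathcal H^{s'}_\infty(E\cap L\cap B(0,R))\ge1/R\qquad(L\in\mathcal L).$$

Given $j_0\ge1$, cover $E$ by dyadic cubes of side at most $2^{-j_0}$, with at most $2^{ju}$ cubes of side $2^{-j}$ for each $j$. Let $E_j$ be the union of the cubes of side $2^{-j}$. Apply subadditivity of content, first on each plane and then on $\mathcal L$. This gives $j\ge j_0$ and $\mathcal L'\subset\mathcal L$ with
$$\mathcal H^{t'}_\infty(\mathcal L')\gtrsim j^{-2},\qquad\mathcal H^{s'}_\infty(E_j\cap L\cap B(0,R))\gtrsim j^{-2}\quad(L\in\mathcal L').$$

Put $\delta=2^{-j}$. Using (6.1), draw $L$ from $\mathcal L'$, and then draw a point from $E_j\cap L\cap B(0,R)$. Let $p$ be this point rounded down to the $\delta$-grid. Letting $j_0\to\infty$ produces a model and an incident pair.

The map $(y,w)\mapsto y$ is uniformly bi-Lipschitz on the planes of $\mathcal L$. So by (2.2), $L$ is $t'$-Frostman and $y$ is $s'$-Frostman over $L$. Since $p$ takes at most $\delta^{-u}$ values, Theorem 4.1(F) gives
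$$u\ge h(p)=h(p\mid L)+I(p;L)\ge s'+e'.$$
This is a contradiction. ∎

### 6.2. Proof of Theorem 1.2

By countable stability, it suffices to bound the dimension of
$$\mathcal E=\{V:\dim\pi_VA<e'\}$$
for each $e'\in(m,u)$. Choose $e\in(e',u)$, and then choose $s$ with
$$a-u<s<\min\{a-e,d+1\}.$$
Since $0\le a-u<k$, we have $0\le d<s<d+1\le k$. Also $(e-m)-(s-d)<2u-a+d-m$. So $\Theta(s,e)$ is at most the bound in the theorem. Suppose, for a contradiction, that $\dim\mathcal E>t>\Theta(s,e)$.

After permuting coordinates, there is a bounded set $\mathcal M\subset\mathbb R^{N\times k}$ with $\mathcal H^t_\infty(\mathcal M)>0$ such that the graph of each $M\in\mathcal M$ is $V^\perp$ for some $V\in\mathcal E$. The map $P_M(y,w)=w-My$ has the same kernel as $\pi_V$, so $\dim P_MA<e'$. Since $A$ is analytic and $s+e<a$, Frostman's lemma gives a compactly supported probability measure $\mu$ on $A$ with $\mu(B(z,r))\lesssim r^{s+e}$.

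Given $j_0\ge1$, cover each $P_MA$ by dyadic cubes of side at most $2^{-j_0}$, with at most $2^{je'}$ cubes of side $2^{-j}$. Pigeonhole as in §6.1. We obtain $j\ge j_0$ and $\mathcal M'\subset\mathcal M$ with $\mathcal H^t_\infty(\mathcal M')\gtrsim j^{-2}$ such that the following holds with $\delta=2^{-j}$. For each $M\in\mathcal M'$ there is a union $X_M$ of at most $\delta^{-e'}$ cubes of side $\delta$ with
$$\mu(P_M^{-1}X_M)\gtrsim j^{-2}.$$

Draw $M$ from $\mathcal M'$ using (6.1). Independently, let $p$ be a $\mu$-random point rounded to the $\delta$-grid. Letting $j_0\to\infty$ produces a model. The event that $P_Mp$ lies within $O(\delta)$ of $X_M$ has probability $\gtrsim j^{-2}=\delta^{o(1)}$. Refine by conditioning on this event, and put $x=[P_Mp]_1$ and $L=(M,x)$.

Then $(p,L)$ is an incident pair. By (2.2), $p$ is $(s+e)$-Frostman and $M$ is $t$-Frostman over $p$. But $I(p;M)=0$, so
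$$I(p;L)=I(p;x\mid M)\le h(x\mid M)\le e'<e.$$
This contradicts Theorem 4.1(D). ∎

### 6.3. Proof of Theorem 1.3

If the theorem fails, there is a sequence of counterexamples with $\eta,\delta\to0$. Let $(p,L)$ be a uniformly random edge of $G$. On the neighbours of a fixed plane, $y$ controls $p$ in a Lipschitz manner, up to an error $O(\delta)$. On the neighbours of a fixed point, $M$ controls $L$ in the same way. So (2.2) gives the hypotheses (S). However,
$$I(p;L)=h(p)+h(L)-h(p,L)\le\limsup\frac{\log(|P||\mathcal L|/|G|)}{\log(1/\delta)}\le e-\varepsilon.$$
This contradicts Theorem 4.1(S). ∎

### 6.4. The expansion bound in Theorem 1.4

Choose $e\in(\alpha,N]$ with $t>\Theta(\beta,e)$. Suppose there is a sequence of counterexamples with $\varepsilon,\delta\to0$. For each $c\in C$, let $G_c$ be a set violating the conclusion. Draw $a,b,c$ independently and uniformly from $A,B,C$. Condition on the event $(a,b)\in G_c$, which has probability at least $\delta^{\varepsilon}=\delta^{o(1)}$. Put
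$$x=[a+cb]_1,\qquad p=(b,a),\qquad L=(-c,x).$$
This is an incident pair, and $-c$ is $t$-Frostman over $p$.

By the choice of $G_c$, we have $h(x\mid c)\le h(a)\le\alpha$. On the other hand, $h(x\mid b,c)=h(a\mid b,c)=h(a)$. Hence
$$I(b;L)=I(b;c)+I(b;x\mid c)=0,$$
and so $b$ is $\beta$-Frostman over $L$. Thus the hypotheses (S) hold. But $I(p;L)\le h(x\mid c)\le\alpha<e$, a contradiction. ∎

### 6.5. Sharpness in Theorems 1.1 and 1.4

The examples are Euclidean versions of the product constructions in [Ga3]. Put $\delta_j=2^{-j!}$ and $J_0=\{0\}$. For $0<\theta\le1$, put
$$J_\theta=\Big\{z\in\mathbb R:\ \sup_j\delta_j^{-1}\operatorname{dist}(z,\delta_j^\theta\mathbb Z)<\infty\Big\}.$$
These are additive groups, with $J_1=\mathbb R$ and $J_\theta J_{\theta'}\subset J_{\theta+\theta'}$ when $\theta+\theta'\le1$. It is classical that $\dim J_\theta=\theta$; see [Fa2, Examples 4.6 and 4.7]. Furthermore,
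$$\dim\prod_iJ_{\theta_i}=\sum_i\theta_i.$$
The lower bound is the product inequality for Hausdorff dimension. For the upper bound, the product is a countable union of sets, each covered by $O(\delta_j^{-\sum\theta_i})$ cubes of side $\delta_j$ for every $j$.

Let $s=d+\sigma$ as before. Let $0\le e<N$, and write $e=l+g$ with $l=\lfloor e\rfloor$. Define
$$A=\mathbb R^l\times J_g\times\{0\}^{N-l-1},\qquad B=\mathbb R^d\times J_\sigma\times\{0\}^{k-d-1}.$$
Let $C$ be the set of $N\times k$ matrices with $M_{ij}=0$ whenever $i>l$ and $j\le d+1$, except that $M_{l+1,d+1}$ ranges over $J_{(g-\sigma)_+}$. Then
$$A+CB\subset A,\qquad\dim C=kN-(d+1)(N-l)+(g-\sigma)_+ .$$
The set $E=B\times A$ has dimension $s+e$. It meets every plane of $\mathcal L=C\times A$ in a bi-Lipschitz copy of $B$, and
$$\dim\mathcal L=t_0+(d+2)l+\max\{g,2g-\sigma\}.$$

Take $e=\mathbf F(s,t)-s$. If $e<N$, then $\dim\mathcal L\ge t$ in each of the three possible cases.

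- If $t\le t_0$, then $l=g=0$.
- If $t>t_0$ and $\min\{\tau,(\sigma+\tau)/2\}<1$, then $l=m$ and $\max\{g,2g-\sigma\}=\tau$.
- Otherwise, $l=m+1$ and $g=0$.

If $e=N$, take $E=B\times\mathbb R^N$, and let $\mathcal L$ consist of all graphs. This completes the proof of Theorem 1.1.

For Theorem 1.4, use the same $A,B,C$ with $s=\beta$ and $e=\alpha$. Replace each factor $J_\theta$, including $J_1=\mathbb R$, by $\delta^\theta\mathbb Z\cap[0,1)$ rounded to the $\delta$-grid. Then $B$ is a $(\delta,\beta,O(1))$-set, and $C$ is a $(\delta,t,O(1))$-set with $t=\lim_{e\downarrow\alpha}\Theta(\beta,e)$. Moreover,
$$|A+CB|_\delta\lesssim|A|\sim\delta^{-\alpha}.$$
After passing to a subset of $A$ of comparable size, we also have $|A|\le\delta^{-\alpha}$. So the conclusion fails at the threshold. ∎
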